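\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\newcommand\eps{\varepsilon}
\newcommand\NN{\mathcal{N}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\div{\operatorname{div}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Exponential bounds for energy-critical NLS]{Exponential spacetime bounds for the energy-critical non-linear Schr\"odinger equation with general data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$ we prove that solutions of $iu_t+\Delta u=|u|^{\frac4{n-2}}u$ on $\R\times\R^n$ with energy at most $E$ have scattering norm at most $C\exp(CE^C)$. Tao obtained this for radial solutions; for general solutions the known bounds were of tower type. The proof applies to all defocusing Hamiltonian systems with the same scaling and phase invariance. In that class the bound is of the right type: we construct a system whose solutions can have scattering norm $\exp(E^c)$.
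\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$ and $p:=\frac{n+2}{n-2}$. This paper concerns the size of solutions of the defocusing energy-critical equation
\begin{equation}\label{nls}
iu_t+\Delta u=|u|^{p-1}u,\qquad u:I\times\R^n\to\C .
\end{equation}
Solutions are taken in $C^0_t\dot H^1_x\cap L^{2p}_{t,x}$ on compact intervals, and they conserve the energy $\int\frac12|\nabla u|^2+\frac1{p+1}|u|^{p+1}\,dx$. The energy and the $L^{2p}_{t,x}$ norm are both invariant under the scaling
\begin{equation}\label{scaling}
u(t,x)\mapsto r^{-(n-2)/2}u(t/r^2,x/r).
\end{equation}
Let $M(E)$ be the supremum of the $L^{2p}_{t,x}$ norms of all solutions of energy at most $E$. By the local theory \cite{CW}, finiteness of $M(E)$ implies global well-posedness and scattering.

The radial problem was solved first, in low dimensions, by Bourgain \cite{B} (see also Grillakis \cite{Gr}). Tao \cite{T1} then treated radial solutions in all dimensions. By dispensing with Bourgain's induction on energy he obtained the bound $C\exp(CE^C)$. For general data, $M(E)$ was shown to be finite by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT2} for $n=3$, by Ryckman and Visan \cite{RV} for $n=4$, and by Visan \cite{V} for $n\ge5$. These proofs use induction on energy, which leads to towers of exponentials whose height grows with $E$, or worse. The last remark of \cite[\S3]{T1} discusses the difficulty of removing the towers. Later proofs by compactness, such as \cite{KV2}, give no explicit bound. As far as we know, no bound by a fixed number of exponentials was available for general data in any dimension.

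Our main result removes the symmetry assumption from Tao's theorem.

\begin{theorem}\label{main}
Let $n\ge3$, and let $u$ be any solution of \eqref{nls} on a compact interval $[t_-,t_+]$ with energy at most $E$. Then
\begin{equation}\label{bound}
\|u\|_{L^{2(n+2)/(n-2)}_{t,x}([t_-,t_+]\times\R^n)}\le C\exp(CE^C),
\end{equation}
where $C$ depends only on $n$.
\end{theorem}

The proof does not use the finiteness of $M(E)$, so it also gives a new proof of scattering.

A footnote in \cite{T1} raises the question of replacing the exponential by a polynomial. We do not settle this for the scalar equation, even for radial data. We do settle it, negatively, for the class of equations to which our proof applies. Let $H$ be a separable complex Hilbert space. Call a $C^1$ function $G:H\to[0,\infty)$ a \emph{defocusing potential} if, for some $A>0$, it and its real gradient $F:=\nabla G$ obey
\begin{equation}\label{G}
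G(\zeta z)=|\zeta|^{p+1}G(z),\qquad |F(z)-F(z')|\le A(|z|+|z'|)^{p-1}|z-z'|
\end{equation}
for all $\zeta\in\C$ and $z,z'\in H$. The corresponding system is
\begin{equation}\label{sys}
iu_t+\Delta u=F(u),\qquad u:I\times\R^n\to H,
\end{equation}
with conserved energy $\int\frac12|\nabla u|^2+G(u)\,dx$. Equation \eqref{nls} is the case $H=\C$, $G(z)=|z|^{p+1}/(p+1)$.

\begin{theorem}\label{upper}
The bound \eqref{bound} holds for solutions of \eqref{sys}, for every defocusing potential, with $C$ depending only on $n$ and $A$.
\end{theorem}

\begin{theorem}\label{lower}
For each $n\ge3$ there are $c>0$ and a defocusing potential on $H=\ell^2$, positive away from the origin, with the following property. For every large $E$, the system \eqref{sys} has a solution on a compact interval with energy at most $E$ and $\|u\|_{L^{2p}_{t,x}}\ge\exp(E^c)$.
\end{theorem}

Thus a polynomial bound for \eqref{nls}, if true, must rest on more than \eqref{G} and the sign of $G$. We make no attempt to match the exponents $c$ and $C$.

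We now outline the proof of Theorem \ref{upper}. As in \cite{T1}, we work on intervals where the free waves issuing from $u(t_\pm)$ are small. The main step is an $\eps$-regularity statement: if the local mass is also polynomially small at one scale, then $u$ concentrates at no smaller scale. At any given time only polynomially many dyadic scales carry more local mass than this. Bisecting the time interval polynomially many times therefore reaches a scale where the statement applies, and this is the source of the exponential.

To prove the $\eps$-regularity statement we zoom in on the largest concentration and write $u=v+w$. Here $w$ is the free evolution of the low frequencies of $u$ at an earlier time $\tau$. By phase invariance, $v$ gains mass only through the pairing of $F(u)$ with $w$. The errors in the interaction Morawetz inequality for $v$ have the same form. By Duhamel's formula this pairing couples $F(u)$ before time $\tau$ with $F(u)$ after time $\tau$, and we control it by averaging in $\tau$. The resulting lemma (Lemma \ref{split}) improves its own hypothesis. Finitely many applications show that $v$ and $w$ are both small, contradicting the concentration.

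Several ingredients come from earlier work. Nested intervals and local mass conservation are used as in \cite{B}, \cite{Gr}, \cite{T1}, and the interaction Morawetz inequality is from \cite{CKSTT1}. Lemma \ref{super} is a variant of the low-frequency decay argument of Killip and Visan \cite[\S6]{KV1}. Estimating a solution minus a free wave is familiar from \cite{B2} and from probabilistic scattering \cite{KMV}. Su and Zhao \cite{SZ}, in a compactness argument for the focusing problem in three dimensions, use a similar cancellation in the mass bracket, as well as the bound $\|F(u)\|_1^2\le\|u\|_4^4\|u\|_6^6$.

For Theorem \ref{lower} we follow the order of construction in Tao's work on supercritical systems \cite{T2}: first the conserved densities, then the solution, and last the potential. The solution concentrates on a finite Cantor set of times, the scenario that \cite{T1} names as the obstacle to a polynomial bound.

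\section{Notation and basic estimates}

Constants $c,C>0$, and those implied by $\lesssim$, depend only on $n$ and $A$, or on exponents that are eventually fixed in terms of $n$. In this section and the next, $u$ solves \eqref{sys} on $[t_-,t_+]$ with energy at most $E$. We may assume $E\ge2$, and we write $X\lessapprox Y$ for $X\le E^CY$. Thus $\|\nabla u(t)\|_2\lessapprox1$.

The inner product on $H$ is linear in the second variable. From \eqref{G} and $G\ge0$ we have
\begin{equation}\label{Gfacts}
\ip z{F(z)}=(p+1)G(z),\quad |F(z)|\le A|z|^p,\quad |F(z)|^2\lesssim G(z)|z|^{p-1}.
\end{equation}
The last bound follows by expanding $G(z-c|z|^{1-p}F(z))\ge0$.

\subsection{Linear estimates}
For $|\sigma|\le n/2$, let $\|f\|_{[\sigma]}$ be the $L^r(\R^n)$ norm, where $\frac nr=\frac n2-\sigma$. Thus $[0]$ is $L^2$, $[1]$ is $L^{p+1}$, $[n/2]$ is $L^\infty$, and $[-\sigma]$ is dual to $[\sigma]$. These norms are log-convex in $\sigma$, and
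\[ \||f|^p\|_{[-1-ps]}=\|f\|_{[1-s]}^p .\]

For real $N>0$, let $P_{\le N}$ be the usual smooth cutoff to frequencies $\lesssim N$, and put $P_{>N}:=1-P_{\le N}$ and $P_N:=P_{\le N}-P_{\le N/2}$. We use freely the estimates
\begin{gather*}
\|e^{it\Delta}f\|_{[\sigma]}\lesssim|t|^{-\sigma}\|f\|_{[-\sigma]}\quad(\sigma\ge0),\qquad
\|P_{\le N}f\|_{[\sigma']}\lesssim N^{\sigma'-\sigma}\|f\|_{[\sigma]}\quad(\sigma'\ge\sigma),\\
\|P_{>N}f\|_{[1-s]}\lesssim N^{-s}\|\nabla f\|_2\quad(0\le s\le1),
\end{gather*}
as well as
\begin{equation}\label{locbern}
\|P_{\le N}f\|_\infty\lesssim N^{n/2}\sup_x\|f\|_{L^2(B(x,1))}\qquad(N\ge1).
\end{equation}
We also need the refined Sobolev inequality \cite{GMO}
\begin{equation}\label{refined}
\|f\|_{[1]}\lesssim\|\nabla f\|_2^{1-2/n}\Big(\sup_NN^{-(n-2)/2}\|P_{\le N}f\|_\infty\Big)^{2/n}
\end{equation}
and the Strichartz estimates, endpoint included \cite{KT}. All of these hold for $H$-valued functions with the same proofs. Applying the Strichartz estimates to difference quotients of $u$ shows that $\nabla u$ has finite Strichartz norms on $[t_-,t_+]$.

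Put $u_\pm(t):=e^{i(t-t_\pm)\Delta}u(t_\pm)$, so that $\|u_\pm\|_{L^{2p}_{t,x}}\lessapprox1$ and
\begin{equation}\label{duhamel}
u(t)=u_-(t)-i\int_{t_-}^te^{i(t-s)\Delta}F(u(s))\,ds.
\end{equation}

\subsection{Local conservation laws}
For a smooth $H$-valued function $v$, put $\NN:=iv_t+\Delta v$ and
\begin{equation}\label{dens}
\begin{gathered}
\rho:=|v|^2,\qquad j:=2\Im\ip v{\nabla v},\qquad \Sigma_{kl}:=4\Re\ip{\partial_kv}{\partial_lv}-\partial_k\partial_l\rho,\\
q:=\nabla\rho_t-8\Re\ip{v_t}{\nabla v}.
\end{gathered}
\end{equation}
Direct computation gives
\begin{equation}\label{laws}
\begin{aligned}
\rho_t+\div j&=2\Im\ip v\NN,\\
j_t+\div\Sigma&=4\Re\ip{\nabla v}\NN-2\nabla\Re\ip v\NN,\\
\partial_t\tr\Sigma+\div q&=-8\Re\ip{v_t}\NN .
\end{aligned}
\end{equation}
For $v=u$ the first right-hand side vanishes. Testing against the square of a bump function and using Cauchy--Schwarz, as in \cite[\S2.2]{T1}, we get
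\begin{equation}\label{mass}
\|u(t)\|_{L^2(B(x,R/2))}\le\|u(t')\|_{L^2(B(x,R))}+CE^{1/2}|t-t'|/R.
\end{equation}

\subsection{Estimates on the non-linearity}

\begin{lemma}\label{far}
If $1<\sigma<2$, $\sigma\le n/2$ and $\tau>0$, then $\|e^{i\tau\Delta}F(u(s))\|_{[\sigma]}\lessapprox\tau^{-(1+\sigma)/2}$.
\end{lemma}

\begin{proof}
Let $D_yf:=f(\cdot+y)-f$. By \eqref{G}, H\"older and interpolation,
\[\|D_yF(u)\|_{[-\sigma]}\lesssim\|u\|_{[1]}^{p-1}\|D_yu\|_{[2-\sigma]}\lessapprox|y|^{\sigma-1}.\]
Hence $\|P_{>M}F(u)\|_{[-\sigma]}\lessapprox M^{1-\sigma}$. Also $\|P_{\le M}F(u)\|_2\lessapprox M$. Take $M=\tau^{-1/2}$, and apply the dispersive estimate to the first piece and Bernstein's inequality to the second.
\end{proof}

Fix $b:=\frac1{2n}$ and $\kappa:=b/p$. We measure concentration by the scale-invariant quantity
\[\alpha_N(t):=N^{-b}\|P_{\le N}u(t)\|_{[1+b]}\lessapprox1 .\]
Interpolating with $\|P_Nu\|_2\lessapprox N^{-1}$ gives
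\begin{equation}\label{interp}
\|P_Nu\|_{[1-s]}\lessapprox N^{-s}(\alpha_N+\alpha_{N/2})^{\frac{1-s}{1+b}}\qquad(0\le s\le1).
\end{equation}

\begin{lemma}\label{super}
Let $N_0,\tau>0$, $M:=\min(N_0,\tau^{-1/2})$ and $\mu\lessapprox1$. Suppose that at some time $\alpha_N\le\mu(N/M)^\kappa$ for all $N\ge M$. Then at that time
\[\|e^{i\tau\Delta}P_{\le N_0}F(u)\|_{[1+b]}\lessapprox\mu^{1+c}M^{2+b}.\]
\end{lemma}

\begin{proof}
Rescale so that $M=1$, and write $u=u_l+u_h$ with $u_l:=P_{\le1}u$. Then $\|u_l\|_{[1+b]}\le\mu$. For $\kappa\le s<1$, summing \eqref{interp} and interpolating gives
\[\|u_h\|_{[1-s]}+\|\nabla u_l\|_{[1-s]}\lessapprox\mu^{\frac{1-s}{1+b}}.\]
We use this with $s=\kappa$ and with $s=pb\le\frac56$. By H\"older,
\begin{align*}
&\|F(u)-F(u_l)\|_{[-1-b]}+\|\nabla F(u_l)\|_{[-1-b]}\\
&\qquad\lesssim\|u_h\|_{[1-\kappa]}^p+\|u_l\|_{[1+b]}^{p-1}\big(\|u_h\|_{[1-pb]}+\|\nabla u_l\|_{[1-pb]}\big)\lessapprox\mu^{\frac{p-b}{1+b}},
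\end{align*}
and $\frac{p-b}{1+b}>1$. By Bernstein, $\|F(u_l)\|_2\lesssim\|u_l\|_{2p}^p\lesssim\mu^p$. Therefore
\[\|P_{\le1}F(u)\|_2+\|P_{>1}F(u)\|_{[-1-b]}\lessapprox\mu^{1+c}.\]
Bernstein's inequality handles the first piece. For the second, $e^{i\tau\Delta}P_{\le N_0}$ maps $[-1-b]$ to $[1+b]$ with norm $\lesssim\min(N_0^{2+2b},\tau^{-1-b})=1$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{upper}}

It suffices to prove Theorem \ref{upper}. Set
\[\delta:=E^{-C_0},\qquad L_0:=\delta^{-10/(b\kappa)},\qquad\eps:=L_0^{-C_1}.\]
Here $C_1$ is large depending on $n$, and $C_0$ is chosen last. No implied constant depends on $C_0$. Consequently $X\lessapprox\delta^c$ makes $X$ smaller than any given negative power of $E$.

\begin{proposition}[$\eps$-regularity]\label{reg}
Suppose that $[-2,0]\subseteq[t_-,t_+]$ and
\[\sup_{-2\le t\le0}\ \sup_x\|u(t)\|_{L^2(B(x,1))}\le\eps,\qquad\|u_-\|_{L^{2p}([-2,0]\times\R^n)}\le\eps.\]
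Then $\|u\|_{L^{2p}([-1,0]\times\R^n)}\lessapprox1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{upper}, given Proposition \ref{reg}]
Write $S(I):=\int_I\int|u|^{2p}$. Divide $[t_-,t_+]$ into $\lessapprox\eps^{-2p}$ intervals on which both $u_+$ and $u_-$ have $L^{2p}_{t,x}$ norm at most $\eps$. Let $I_0$ be one of them. Put $K:=\lceil\eps^{-8}\rceil$, and choose $I_0\supset I_1\supset\dots\supset I_K$ so that $I_{k+1}$ is a half of $I_k$ with $S(I_{k+1})\ge S(I_k)/2$. Fix $t_*\in I_K$ and let
\[\mu(R):=R^{-1}\sup_x\|u(t_*)\|_{L^2(B(x,R))},\qquad R_k:=\eps^{-2}|I_k|^{1/2}.\]
By Bernstein's inequality,
\[\mu(R)\lesssim\sum_{N\text{ dyadic}}\min\big((NR)^{-1},(NR)^{(n-2)/2}\big)\|\nabla P_Nu(t_*)\|_2 .\]
Schur's test gives $\sum_k\mu(R_k)^2\lesssim E$, so $\mu(R_k)\lessapprox\eps^4$ for some $k\le K$. By \eqref{mass},
\[\|u(t)\|_{L^2(B(x,R_k/2))}\lessapprox\eps^2|I_k|^{1/2}\qquad(t\in I_k,\ x\in\R^n).\]
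Rescale $I_k$ to $[-2,0]$. Proposition \ref{reg} controls its right half. The time-reversed proposition, with $u_+$ in place of $u_-$, controls its left half. Hence $S(I_0)\le2^KS(I_k)\lessapprox2^K$. Since $\eps^{-1}$ is a fixed power of $E$, \eqref{bound} follows.
\end{proof}

We shall deduce Proposition \ref{reg} from the following statement, which says that there is no largest concentration.

\begin{proposition}\label{liouville}
Suppose that $[-L_0,0]\subseteq[t_-,t_+]$, and that for all $t\in[-L_0,0]$, $N\ge1/L_0$ and $1+\frac b2\le\sigma\le\frac n2$,
\begin{align}
\alpha_N(t)&\le\max(\delta,(2N)^\kappa),\label{Ha}\\
\|P_{\le N}u_-(t)\|_{[\sigma]}&\le N^{\sigma-1}/L_0.\label{Hb}
\end{align}
Then there is no $N_0$ with $\alpha_{N_0}(0)=N_0^\kappa>\delta$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{reg}, given Proposition \ref{liouville}]
We first check \eqref{Hb} for $t\in[-2,0]$ and $N\ge1$. Rescale so that $N=1$; the time interval then has length at least $2$. The function $t\mapsto\|P_{\le1}u_-(t)\|_\infty$ has $L^{2p}$ norm $O(\eps)$ and Lipschitz constant $\lessapprox1$, so it is $\lessapprox\eps^{1/2}$ everywhere. Interpolation with $[1]$ gives \eqref{Hb} if $C_1$ is large.

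Call a pair $(t,N)\in[-2,0]\times[1,\infty)$ \emph{bad} if $\alpha_N(t)>\delta$, and define its radius to be $r:=\alpha_N(t)^{1/\kappa}/N$. By \eqref{locbern} and interpolation, $\alpha_N(t)\lessapprox(N\eps)^c$. Thus every bad pair has $N\ge\eps^{-1/2}$, and hence $r\lessapprox\eps^{1/2}$. In particular $r\le1/L_0$.

Suppose there is a bad pair with $t\in[-1,0]$. Whenever some bad pair with time in $[t-L_0r^2,t]$ has radius greater than $2r$, move to that pair. The radii at least double and are at most $1/L_0$. So the process stops, and all the times examined lie in $[-2,0]$. Translate and rescale so that the final pair has time $0$ and radius $1$. Then \eqref{Ha} and \eqref{Hb} hold, and the frequency $N_0$ of the final pair contradicts Proposition \ref{liouville}.

Hence $\alpha_N(t)\le\delta$ for all $t\in[-1,0]$ and $N\ge1$. By Bernstein and \eqref{refined}, on this interval we have $\|P_{\le1}u\|_\infty\lesssim\delta$ and $\|P_{>1}u\|_{[1]}\lessapprox\delta^{2/n}$. Now
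\[|\nabla F(u)|\lesssim(|P_{\le1}u|^{p-1}+|P_{>1}u|^{p-1})|\nabla u|.\]
Place the two terms in $L^1_tL^2_x$ and $L^2_tL^{2n/(n+2)}_x$ respectively. The Strichartz norm $X$ of $\nabla u$ on $[-1,0]$ then obeys $X\lessapprox1+\delta^cX$. So $X\lessapprox1$, and Sobolev embedding completes the proof.
\end{proof}

The rest of this section proves Proposition \ref{liouville}. We assume \eqref{Ha} and \eqref{Hb}, and suppose for contradiction that $N_0$ exists.

\begin{lemma}\label{size}
We have $1\lessapprox N_0\lessapprox1$, and hence $1\lessapprox\alpha_{N_0}(0)$.
\end{lemma}

\begin{proof}
Let $\mu:=N_0^\kappa=\alpha_{N_0}(0)\lessapprox1$. Since $\mu>\delta$, \eqref{Ha} gives $\alpha_N(t)\le2\mu(N/M)^\kappa$ whenever $1/L_0\le M\le N_0$ and $N\ge M$. Apply $P_{\le N_0}$ to \eqref{duhamel} at time $0$. Use \eqref{Hb} for the free term, Lemma \ref{far} for $s<-L_0$, and Lemma \ref{super} for $s\ge-L_0$. This gives
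\[\mu\lessapprox L_0^{-1}+(N_0^2L_0)^{-b/2}+\mu^{1+c}.\]
As $N_0>\delta^{1/\kappa}$, the first two terms are at most $\delta^2\le\mu^2$. Hence $1\lessapprox\mu$.
\end{proof}

To discard the very low amplitudes, define
\[u_L:=u1_{|u|>1/L},\qquad f_{\gamma,L}(t):=\||u_L(t)|^p\|_{[-\gamma]}.\]
Decreasing $L$ decreases $f_{\gamma,L}$. We also put
\[Z(v):=\int|v|^4\,dx\quad(n=3),\qquad Z(v):=\iint\frac{|v(x)|^2|v(y)|^2}{|x-y|^3}\,dx\,dy\quad(n\ge4).\]
The next lemma is the heart of the argument.

\begin{lemma}\label{split}
Let $1+\frac b2\le\gamma<2$, $\gamma\le\frac n2$ and $0\le a\le1$. Let $L$ be large, with $[t_0-L,t_0]\subseteq[-L_0,0]$, and suppose that
\begin{equation}\label{hyp}
\int_{t_0-T}^{t_0}f_{\gamma,L}^2\,dt\lessapprox T^{1-a}\qquad(1\le T\le L).
\end{equation}
Let $1\le T\le L^c$ and $m:=T^{2-\gamma-a}$. Then on $[t_0-T,t_0]$ we can write $u=v+w$, where $w$ has frequencies $\lesssim m^{-1/2}$, $\|\nabla v(t)\|_2\lessapprox1$, and
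\[\|v(t)\|_2^2\lessapprox m,\qquad\|w(t)\|_{[\gamma]}\lessapprox T^{1-\gamma},\qquad\int_{t_0-T}^{t_0}Z(v(t))\,dt\lessapprox m^{3/2}.\]
\end{lemma}

\begin{proof}
Translate $t_0$ to $0$. Write $f:=f_{\gamma,L}$ and $\Lambda:=m^{-1/2}\in[T^{-1/2},T^{1/2}]$. Let $\lambda:=AL^{-(p+1)}$ and $\Omega:=\{G(u)>\lambda\}$, and split $F(u)=F^\sharp+F^\flat$ with $F^\sharp:=F(u)1_\Omega$.

By \eqref{Gfacts}, we have $|u|>1/L$ on $\Omega$, while $|F(u)|^2\lesssim L^{1-p}|u|^{p+1}$ off $\Omega$. Thus
\begin{equation}\label{sharpflat}
\|F^\sharp(t)\|_{[-\gamma]}\lesssim f(t),\qquad\|F^\flat(t)\|_2\lessapprox L^{-2/(n-2)}.
\end{equation}
If $c$ is small, this gives $T\|F^\flat(t)\|_2\lessapprox m^{1/2}$.

\emph{Choice of the free wave.} For $\tau\in[-3T,-2T]$ let
\[w_\tau(t):=e^{i(t-\tau)\Delta}P_{\le\Lambda}u(\tau)=P_{\le\Lambda}u_-(t)-i\int_{t_-}^\tau e^{i(t-s)\Delta}P_{\le\Lambda}F(u(s))\,ds.\]
We estimate this in $[\gamma]$ for $\tau<t\le0$. Put $T_1:=L^{1/n}\ge4T$. The free term is $\lessapprox T/L$ by \eqref{Hb}. The times $s<-T_1$ contribute $\lessapprox T_1^{-(\gamma-1)/2}$ by Lemma \ref{far}. On $[-T_1,\tau]$, the term $F^\flat$ contributes $\lessapprox\Lambda^\gamma T_1L^{-2/(n-2)}\le TL^{-1/n}$. If $c$ is small, all three are $\lessapprox T^{-2}$.

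For $F^\sharp$ we use the dispersive estimate. By \eqref{hyp}, Cauchy--Schwarz and dyadic summation,
\[\int_{-T_1}^{-2T}|s|^{-\gamma}f(s)\,ds\lessapprox T^{1-\gamma-a/2}.\]
It follows that
\begin{equation}\label{wtau}
\|w_\tau(t)\|_{[\gamma]}\lessapprox\int_{-4T}^\tau(t-s)^{-\gamma}f(s)\,ds+T^{1-\gamma-a/2},
\end{equation}
and that $\|w_\tau(t)\|_{[\gamma]}\lessapprox T^{1-\gamma}$ for $t\in[-T,0]$.

Now average in $\tau$. For given $s<t$, the set of $\tau\in[s,t]$ has measure $t-s$. So \eqref{wtau}, Young's inequality (using $\gamma<2$) and \eqref{hyp} give
\begin{align*}
\frac1T\int_{-3T}^{-2T}\int_\tau^0f(t)\|w_\tau(t)\|_{[\gamma]}\,dt\,d\tau
&\lessapprox\frac1T\iint_{-4T<s<t<0}\frac{f(t)f(s)}{(t-s)^{\gamma-1}}\,ds\,dt+m\\
&\lessapprox m .
\end{align*}
Fix a $\tau$ at which the inner integral is at most its mean, and put $w:=w_\tau$. Until the end of the proof, spacetime integrals are over $[\tau,0]\times\R^n$. Since $\|\nabla w\|_{[\gamma]}\lesssim\Lambda\|w\|_{[\gamma]}$, we have
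\begin{equation}\label{pair}
\iint|F^\sharp||w|\lessapprox m,\qquad\iint|F^\sharp||\nabla w|\lessapprox m^{1/2}.
\end{equation}

\emph{Mass.} The function $v:=u-w$ solves $iv_t+\Delta v=F(u)$ and has $\|\nabla v\|_2\lessapprox1$. Its initial value $v(\tau)=P_{>\Lambda}u(\tau)$ has squared $L^2$ norm $\lessapprox m$. By Strichartz, $v\in C^0_tH^1_x$ and $v,\nabla v\in L^2_tL^{p+1}_x$. This regularity justifies the integrated identities below: apply \eqref{laws} to $P_{\le R}v$ and let $R\to\infty$.

Since $\ip u{F^\sharp}$ is real,
\[\Im\ip v{F(u)}=\Im\ip v{F^\flat}-\Im\ip w{F^\sharp}.\]
Integrating the first law in \eqref{laws} and using \eqref{sharpflat} and \eqref{pair}, we get $\sup_t\|v\|_2^2\lessapprox m+m^{1/2}\sup_t\|v\|_2$. Hence
\begin{equation}\label{vmass}
\sup_t\|v\|_2^2+\iint|\Im\ip v{F(u)}|\lessapprox m.
\end{equation}

\emph{Interaction Morawetz inequality.} We have $\Re\ip{\nabla u}{F^\sharp}=\nabla(G(u)-\lambda)_+$. So the right-hand side of the second law in \eqref{laws} equals $-\nabla\Pi+X-\nabla Y$, where
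\begin{gather*}
\Pi:=2(p+1)G(u)1_\Omega-4(G(u)-\lambda)_+\ge0,\\
X:=4\Re\big(\ip{\nabla v}{F^\flat}-\ip{\nabla w}{F^\sharp}\big),\qquad Y:=2\Re\big(\ip v{F^\flat}-\ip w{F^\sharp}\big).
\end{gather*}
By \eqref{sharpflat}, \eqref{pair} and \eqref{vmass}, $\iint|X|\lessapprox m^{1/2}$ and $\iint|Y|\lessapprox m$.

Let $\varphi(x):=(\nu^2+|x|^2)^{1/2}$ with $\nu>0$. With $\rho,j$ the densities of $v$, put
\[\mathcal M(t):=\iint\rho(y)\nabla\varphi(x-y)\cdot j(x)\,dx\,dy.\]
Since $\|j\|_1\lessapprox m^{1/2}$, we have $|\mathcal M|\lessapprox m^{3/2}$. Suppressing the argument $x-y$ of $\varphi$,
\begin{align*}
\mathcal M'={}&\iint\partial_k\partial_l\varphi\,\big[4\rho(y)\Re\ip{\partial_kv}{\partial_lv}(x)-j_k(x)j_l(y)\big]+\iint\Delta\varphi\,\rho(y)\Pi(x)\\
&+\iint(-\Delta^2\varphi)\rho(x)\rho(y)+\iint\rho(y)\big(\nabla\varphi\cdot X(x)+\Delta\varphi\,Y(x)\big)\\
&+2\iint\Im\ip v{F(u)}(y)\,\nabla\varphi\cdot j(x).
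\end{align*}
The first integral is non-negative, as one sees by symmetrizing in $x,y$ and using the convexity of $\varphi$ and $|e\cdot j|\le2|v||e\cdot\nabla v|$. The second is also non-negative.

By Hardy's inequality,
\[\sup_x\int\Delta\varphi(x-y)\rho(y)\,dy\lesssim\|v\|_2\|\nabla v\|_2\lessapprox m^{1/2}.\]
Hence the last two terms have time integral $\lessapprox m^{3/2}$. Finally, $-\Delta^2\varphi$ is non-negative. As $\nu\to0$ it tends to $8\pi$ times the Dirac mass if $n=3$, and to $(n-1)(n-3)|x|^{-3}$ if $n\ge4$. Integrating in time and using Fatou's lemma gives the bound on $Z$.
\end{proof}

From now on $L$ always has the form $\delta^{-c}$, and $c$ is decreased finitely many times. We first use the mass bound in Lemma \ref{split} to obtain spatial decay.

\begin{lemma}\label{decay}
Let $0\le s<s_1:=\min(1,\frac{n-2}2)$. Then, for some $L=\delta^{-c}$,
\begin{equation}\label{P}
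\|u_L(t)\|_{[1-s]}\lessapprox1\qquad(-L\le t\le0).
\end{equation}
\end{lemma}

\begin{proof}
We begin with $s=\kappa/2$ and $L=1/\delta$. Let $N_1:=\delta^{1/\kappa}$. By \eqref{Ha}, $\alpha_N\lessapprox\min(1,N)^\kappa$ for $N\ge N_1$. Since $\frac{1-s}{1+b}>\frac12$, we can sum \eqref{interp} to get $\|P_{>N_1}u\|_{[1-s]}\lessapprox1$. Also $\|P_{\le N_1}u\|_\infty\lessapprox N_1^{(n-2)/2}$, which is less than $\delta/2$. Thus $|u_L|\le2|P_{>N_1}u|$, and \eqref{P} follows.

Now suppose \eqref{P} holds for some $\kappa/2\le s<s_1/p$, and put $\gamma:=1+ps$. Then $f_{\gamma,L}\lessapprox1$ on $[-L,0]$. Apply Lemma \ref{split} with $a=0$, with $L/2$ in place of $L$, and with any $t_0\in[-L/2,0]$. For each $1\le T\le L^c$ we obtain $u(t_0)=v+w$ with
\[\|v\|_2\lessapprox T^{1-\gamma/2},\qquad\|w\|_{[\gamma]}\lessapprox T^{1-\gamma}.\]
At height $\lambda:=T^{1-\gamma/2-n/4}$, Chebyshev's inequality gives
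\[|\{|u(t_0)|>\lambda\}|\lessapprox T^{n/2}=\lambda^{-n/(\frac n2-1+ps)}.\]
This is the weak form of a $[1-ps]$ bound, valid for $L^{-c}\le\lambda\le1$. Heights above $1$ are controlled by the $[1]$ norm. Thus \eqref{P} holds, with a smaller $L$, for every exponent in $[0,ps)$. Since $p>1$, finitely many steps reach any $s<s_1$.
\end{proof}

Next we bring in the Morawetz bound.

\begin{lemma}\label{gain}
There are $\frac32\le\gamma<2$ with $\gamma\le\frac n2$, and $0\le a\le1$ with $\gamma+a>2$, such that \eqref{hyp} holds for $t_0=0$ and some $L=\delta^{-c}$.
\end{lemma}

\begin{proof}
By Lemma \ref{decay}, \eqref{hyp} holds with $\gamma=\frac32$ and $a=0$.

Let $n=3$. Then $f_{3/2,L}=\|u_L\|_5^5$, and $\|u_L\|_4\lessapprox1$ by Lemma \ref{decay}. Suppose \eqref{hyp} holds with $\gamma=\frac32$ and some $a\le\frac12$, and apply Lemma \ref{split}. We have $|u_L|^5\le32|v|^5+2|w||u_L|^4$ and $\|w\|_\infty\lessapprox T^{-1/2}$. Also $\|v\|_5^{10}\le\|v\|_4^4\|v\|_6^6\lessapprox Z(v)$. Hence
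\[\int_{-T}^0f_{3/2,L}^2\,dt\lessapprox T^{\frac32(\frac12-a)}\qquad(1\le T\le L^c).\]
This improves $a=0$ to $a=\frac14$, and then $a=\frac14$ to $a=\frac58$, which suffices.

Let $n\ge4$, and put $\ell(t):=\sup_x\|u(t)\|_{L^2(B(x,1))}\lessapprox1$. Apply Lemma \ref{split} with $\gamma=\frac32$ and $a=0$. By Bernstein, $\|w\|_\infty\lessapprox T^{-1/2}$, so $\ell^4\lessapprox Z(v)+T^{-2}$. Thus
\begin{equation}\label{ell}
\int_{-T}^0\ell(t)^4\,dt\lessapprox T^{3/4}\qquad(1\le T\le L^c).
\end{equation}

We claim that $\|u_L\|_{[1-1/p]}\lessapprox\ell^c$. By Lemma \ref{decay} we may assume $0<\ell\le1$. Put $N:=\ell^{-1/n}$, so that $|P_{\le N}u|\le C\ell^{1/2}$ by \eqref{locbern}. Where $|u|>2C\ell^{1/2}$ we have $|u|\le2|P_{>N}u|$, and this part has norm $\lessapprox N^{-1/p}$. On the remaining set, interpolate the bound $|u|\le2C\ell^{1/2}$ with \eqref{P} for a fixed $s\in(1/p,1)$. This proves the claim.

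The claim says that $f_{2,L}\lessapprox\ell^c$. Since $f_{1,L}\lessapprox1$, interpolation gives $f_{\gamma,L}\lessapprox\ell^{c/2}$ for all $\gamma\in[\frac32,2]$. By \eqref{ell} and H\"older, \eqref{hyp} then holds for all these $\gamma$ with a single $a\in(0,\frac14]$. Choose $\gamma\in(2-a,2)$.
\end{proof}

Finally, apply Lemma \ref{split} with the exponents of Lemma \ref{gain} and with $T=L^c$. Since $2-\gamma-a<0$, we obtain $u(0)=v+w$ with
\[\|v\|_2+\|w\|_{[\gamma]}\lessapprox\delta^c.\]
By Bernstein and Lemma \ref{size}, $\|P_{\le N_0}u(0)\|_{[\gamma]}\lessapprox\delta^c$. Interpolating with $[1]$ gives $\alpha_{N_0}(0)\lessapprox\delta^c$. For $C_0$ large this contradicts Lemma \ref{size}. This proves Proposition \ref{liouville}, and with it Theorems \ref{upper} and \ref{main}. \qed

\section{Proof of Theorem \ref{lower}}

In this section $K$ is a large integer, and $X\lessapprox Y$ now means $X\le K^CY$. Constants depend only on $n$ and on the number of derivatives taken.

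\begin{proposition}\label{example}
There is a defocusing potential $G_K$ on a separable Hilbert space, positive away from the origin and with $A\lessapprox1$, for which \eqref{sys} has a solution with energy $\lessapprox1$ and $2^K\lessapprox\iint|u|^{2p}$.
\end{proposition}

This implies Theorem \ref{lower}. Indeed, replacing $(u,G_K)$ by $(Bu,B^{1-p}G_K)$ with a suitable $1\le B\lessapprox1$, we may assume that $A=1$. On the orthogonal sum of the spaces, $G(z):=\sum_KG_K(z_K)$ is then a defocusing potential with $A=1$, and each of the solutions solves the resulting system. Given $E$, take $K$ to be a small power of $E$.

The solution is built from Gaussian clouds of mass. Each cloud lends nearly all of its energy to a much lighter one, which falls into the origin, rebounds, and returns the energy. The cloud does this twice, and the lighter clouds behave in the same way, for $K$ generations. The parameters are
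\begin{gather*}
\eta:=1/K,\qquad\vartheta:=1-\eta,\qquad s_*:=1-\tfrac\eta{4n},\qquad\ell:=\tfrac1{128},\\
\lambda:=K^{C_2},\qquad\tau:=\lambda^{-1/2},\qquad h:=\lambda^{-2},
\end{gather*}
where $C_2$ is large depending on $n$.

\subsection{The densities}
The \emph{field} of a smooth function $v$ is the tuple $(\rho,j,\Sigma,V,q)$, where $V:=\frac1{p+1}\Re\ip v\NN$ and the other entries are given by \eqref{dens}. Fields add under orthogonal sums. For any such tuple put
\[S:=\Sigma+2(p-1)VI,\qquad e:=\tr\Sigma+8V=\tr S-\tfrac{16}{n-2}V.\]
We specify tuples through $S$ rather than $\Sigma$. Call a tuple \emph{conservative} if
\begin{equation}\label{cons}
\rho_t+\div j=0,\qquad j_t+\div S=0,\qquad e_t+\div q=0.
\end{equation}
By \eqref{laws}, if the field of $v$ is conservative then
\begin{equation}\label{star}
\ip v\NN=(p+1)V,\qquad\Re\ip{\nabla_{t,x}v}\NN=\nabla_{t,x}V.
\end{equation}
The laws \eqref{cons} are preserved by the scaling that \eqref{scaling} induces on fields. They are also preserved by the speed-up
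\[(\rho,j,\Sigma,V,q)^h:=(\rho,h^{-1}j,h^{-2}\Sigma,h^{-2}V,h^{-3}q)(t/h,x).\]

Let $\Gamma_s:=(4\pi s)^{-n/2}e^{-|x|^2/4s}$, so that $\partial_s\Gamma_s=\Delta\Gamma_s$. With $s:=1+t^2$, the basic cloud $\mathbf C$ is
\[\rho=\Gamma_s,\qquad j=-\dot s\nabla\Gamma_s,\qquad S=\dot s^2\nabla^2\Gamma_s+2\Gamma_sI,\qquad V=\lambda^{-3}\Gamma_s.\]
It is conservative if $q$ is a suitable combination of $\nabla\Gamma_s$ and $\nabla\Delta\Gamma_s$ with coefficients polynomial in $t$.

Let $\mathbf C'$ be $\vartheta$ times the rescaling of $\mathbf C$ by $r=1/\lambda$. With $m:=\vartheta\lambda^{-2}$ and $s':=\lambda^{-2}+\lambda^2t^2$, it has
\[\rho'=m\Gamma_{s'},\qquad j'=-m\dot s'\nabla\Gamma_{s'},\qquad\int S'\,dx=2\vartheta I,\qquad V'=\vartheta\lambda^{-3}\Gamma_{s'}.\]
Fix a smooth $0\le\chi_0\le1$, equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. Put $\chi(t):=\chi_0(\lambda t)^2$. On the support of $\dot\chi$ we have $2\ell\le s'\le\frac18$.

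A function $R(t,x)$ is a \emph{remainder of size $\mu$} if $R=\Gamma_\ell*\tilde R$, where
\[|\partial_t^i\partial_y^\beta\tilde R(t,y)|\le K^{C_{i,\beta}}\lambda^{C_i}\mu\,\langle y\rangle^{-2}\Gamma_{1-\ell}(y)\]
for all $i,\beta$. Here the constants do not depend on $C_2$, and the factor $\lambda^{C_i}$ is absent when $i=0$. Each $\Gamma_\sigma$ with $2\ell\le\sigma\le s_*$ is a remainder of size $1$.

\begin{lemma}\label{correct}
There is a tuple $\mathbf R$ of remainders, supported in $|t|\le\tau$, such that $\chi\mathbf C'+\mathbf R$ is conservative. Its components satisfy
\[S_{\mathbf R}=(-2\vartheta\chi\Gamma_{s_*}+D)I,\qquad V_{\mathbf R}=-\vartheta\lambda^{-3}\chi\Gamma_{s_*},\]
where $D$, $\rho_{\mathbf R}$ and $j_{\mathbf R}$ have size $\lambda^{-1/2}$. The flux $q_{\mathbf R}$ has size $\lambda^C$.
\end{lemma}

\begin{proof}
Define
\[\Psi:=-m\dot\chi\int_{s'}^{s_*}\Gamma_\sigma\,d\sigma,\qquad B:=m\dot\chi\dot s'\Gamma_{s'}+\Psi_t+2\vartheta\chi\Gamma_{s_*}.\]
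These are remainders of sizes $\lambda^{-1}$ and $1$, supported in $|t|\le1/(4\lambda)$. They satisfy
\[\Delta\Psi=m\dot\chi(\Gamma_{s'}-\Gamma_{s_*}),\qquad\int B\,dx=\partial_t^2\big(m\chi(s'-s_*)\big).\]
Next put
\[\Phi:=-\chi_0(t/\tau)\int_{-\infty}^t(t-t')B(t')\,dt',\qquad D:=\Phi_{tt}+B.\]
Then $\Phi$ and $\Phi_t$ have size $\lambda^{-1}$. Every term of $D$ has a derivative on the cutoff, so $D$ has size $(\lambda\tau)^{-1}=\lambda^{-1/2}$. Moreover $\int\Phi\,dx=-m\chi(s'-s_*)$, and so $\int D\,dx=0$.

Take $S_{\mathbf R}$ and $V_{\mathbf R}$ as stated, and
\[\rho_{\mathbf R}:=\Delta\Phi-m\chi\Gamma_{s_*},\qquad j_{\mathbf R}:=-\nabla(\Psi+\Phi_t).\]
The first two laws in \eqref{cons} follow by substitution.

For the third we need $-\div q_{\mathbf R}=\dot\chi e'+\partial_te_{\mathbf R}$. The right-hand side has integral zero, because $\int e_{\mathbf R}=-\chi\int e'$ and $\int e'$ is constant. It is a superposition of functions $\Gamma_\sigma$ and $\Delta\Gamma_\sigma$ with $2\ell\le\sigma\le s_*$. As the integral vanishes, we may replace each undifferentiated $\Gamma_\sigma$ by
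\[\Gamma_\sigma-\Gamma_{s_*}=-\Delta\int_\sigma^{s_*}\Gamma_{\sigma'}\,d\sigma'.\]
The right-hand side is thus the Laplacian of a remainder, and this defines $q_{\mathbf R}$.
\end{proof}

Let $\mathbf R^*$ be $\mathbf R$ with the remainder $h^2\dot\chi\nabla\rho'$ added to its flux. The purpose of this term will appear shortly. Put
\[\mathbf D:=\mathbf C+\mathbf R^*(\cdot-2\tau)+\mathbf R^*(\cdot+2\tau),\]
where the translations are in time.

\subsection{From densities to functions}
Write $X=(t,x)$. Let $\mathbf k(X)\in L^2(\R^{n+1})$ be the function $(\xi',\omega')\mapsto e^{i(\xi'\cdot x-\omega't)}$ multiplied by the square root of the standard Gaussian density. Then $\ip{\mathbf k(X)}{\mathbf k(X')}=e^{-|X-X'|^2/2}$.

\begin{lemma}\label{realize}
On $|t|\le h\lambda$, each of $\mathbf C^h$ and $\mathbf D^h$ is the field of a smooth function of the form $W=W'\otimes\mathbf k$. With $s=1+(t/h)^2$, it obeys
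\[\Gamma_s\lessapprox|W|^2,\qquad\Gamma_s\lessapprox V,\qquad|\partial_{t,x}^\beta W|\lessapprox e^{-|x|^2/(10s)}.\]
\end{lemma}

\begin{proof}
Each component of $\mathbf C$ or $\mathbf D$ is the convolution of $\Gamma_\ell$ with a function that we mark by a tilde. Consider, before the speed-up and for $|t|\le\lambda$, the matrix
\[\Theta:=\tilde S/\tilde\rho-\tilde j\otimes\tilde j/\tilde\rho^2.\]
For $\mathbf C$ we have $\tilde\rho=\Gamma_{s-\ell}$ and $\Theta=\frac{2(1-\ell)}{s-\ell}I\ge\lambda^{-2}I$.

The tuple $\mathbf D$ differs from $\mathbf C$ only for $|t|\le3\tau$, and at most one correction is present at any time. At these times $\Gamma_{1-\ell}\lesssim\Gamma_{s-\ell}$ and $\vartheta\Gamma_{s_*-\ell}\le(1-\frac34\eta)\Gamma_{s-\ell}$. Lemma \ref{correct} therefore gives $\tilde\rho\sim\Gamma_{s-\ell}$ and
\[\Theta\ge\big(2-2(1-\tfrac34\eta)-K^C\lambda^{-1/2}\big)I\ge\eta I,\]
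provided $C_2$ is large. We now fix $C_2$, so that $\lambda\lessapprox1$.

In both cases $\frac\eta2\lambda^{-3}\Gamma_{s-\ell}\le\tilde V\le\lambda^{-3}\Gamma_{s-\ell}$. This gives the two lower bounds in the lemma. It also shows that replacing $\tilde S$ by $\tilde\Sigma$ leaves $\Theta\ge\frac12\lambda^{-2}I$. After the speed-up we therefore have
\begin{equation}\label{hot}
\tilde\Sigma/\tilde\rho-\tilde j\otimes\tilde j/\tilde\rho^2\ge\tfrac12\lambda^2I.
\end{equation}
Moreover, every derivative of every tilded component is $\lessapprox\langle y\rangle^C\tilde\rho$.

For a weight $g(t,y,\xi,\omega)>0$, consider the superposition of wave packets
\[W'(t,x):=\Big((y,\xi,\omega)\mapsto\sqrt{g(t,y,\xi,\omega)\Gamma_\ell(x-y)}\,e^{i(\xi\cdot x-\omega t)}\Big)\in L^2(\R^{2n+1}).\]
The function $W=W'\otimes\mathbf k$ has total frequencies $\Xi:=\xi+\xi'$ and $\varpi:=\omega+\omega'$. Let $[\,\cdot\,]$ denote integration in $(\xi,\omega,\xi',\omega')$ against $g$ times the standard Gaussian. We use the identity
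\[4\nabla\sqrt{\Gamma_\ell}\otimes\nabla\sqrt{\Gamma_\ell}=\nabla^2\Gamma_\ell+\tfrac1{2\ell}\Gamma_\ell I.\]
It shows that the field of $W$ is the convolution of $\Gamma_\ell$ with
\begin{gather*}
\tilde\rho=[1],\qquad\tilde j=2[\Xi],\qquad\tilde\Sigma=4[\Xi\otimes\Xi]+\tfrac1{2\ell}\tilde\rho I,\\
(p+1)\tilde V=[\varpi-|\Xi|^2]-\tfrac n{8\ell}\tilde\rho+\tfrac14\Delta\tilde\rho,\qquad\tilde q=8[\varpi\Xi]-\nabla\tilde\rho_t.
\end{gather*}

At each $(t,y)$ these equations prescribe the total mass of $g$, the means of $\xi$ and $\omega$, the covariance of $\xi$, and the covariance of $\omega$ with $\xi$. By \eqref{hot}, the prescribed covariance of $\xi$ is at least $I$. So we may take $g/\tilde\rho$ to be the density under which $\xi$ is Gaussian and $\omega$ is an affine function of $\xi$ plus an independent standard Gaussian.

The mean, covariance and inverse covariance of this Gaussian, and their time derivatives, are $\lessapprox\langle y\rangle^C$. Hence
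\[|\partial^\beta_{t,x}W|^2\lessapprox\int\langle y\rangle^C\Gamma_{s-\ell}(y)\,\langle x-y\rangle^C\Gamma_\ell(x-y)\,dy\lessapprox e^{-|x|^2/(5s)}.\qedhere\]
\end{proof}

We now work on the slab $|t|\le h$. Let $r_k:=\lambda^{-k}$, and take a binary tree with levels $0,\dots,K$. The root has time $0$. A node $Q$ of level $k<K$ has two children, with times $t_Q\pm2h\tau r_k^2$. For $Q$ of level $k$ define
\[w_Q(t,x):=\vartheta^{k/2}r_k^{-(n-2)/2}\chi_0\Big(\frac{t-t_Q}{h\lambda r_k^2}\Big)W\Big(\frac{t-t_Q}{r_k^2},\frac x{r_k}\Big).\]
Here $W$ has field $\mathbf D^h$ if $k<K$ and $\mathbf C^h$ if $k=K$. Note that $\vartheta^k\ge\frac14$. Nodes of the same level have disjoint time supports. The cutoff of a node equals $1$ on the supports of its corrections and of its descendants, and that of the root equals $1$ on the slab.

Multiplying a function by a real $\psi(t)$ multiplies its field by $\psi^2$ and then subtracts $(\psi^2)_t\nabla\rho$ from the flux. This last term is exactly cancelled by the term added to $\mathbf R$ in the field of the parent. Therefore the field of $\bigoplus_Qw_Q$ is $\mathbf C^h$ plus rescaled, translated multiples of $(\chi\mathbf C'+\mathbf R)^h$. In particular it is conservative.

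To locate points with large $|x|$ we add a wide free wave. Let
\[\gamma:=\Gamma_{1000+it},\qquad w_\infty:=(\gamma,\nabla\gamma,\Delta\gamma)\in\C^{n+2},\qquad w:=w_\infty\oplus\bigoplus_Qw_Q.\]
With $\NN:=iw_t+\Delta w$, the function $w$ obeys \eqref{star}, and $V\ge0$. At most $K+1$ nodes are present at any time, so $\|\nabla w(t)\|_2\lessapprox1$. Each of the $2^K$ leaves contributes at least $K^{-C}$ to $\iint|w|^{2p}$, on disjoint time intervals.

\subsection{The potential}
It remains to express $\NN$ as the gradient of a potential evaluated at $w$. Let $\mathcal T$ be the set of times of the leaves, and put
\[d(X):=\min\big(1,\ r_K+|x|+\dist(t,\mathcal T)^{1/2}\big),\qquad|X'-X|_X:=\frac{|x'-x|}{d(X)}+\frac{|t'-t|}{d(X)^2}.\]
Then $d(X')\sim d(X)$ when $|X'-X|_X\le c$.

If a node of level $k$ is present at time $t$, then $d\le2r_k+|x|$. Lemma \ref{realize} therefore gives
\begin{equation}\label{ub}
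\sum_Q|\partial_t^i\partial_x^\beta w_Q|\lessapprox d^{-\frac{n-2}2-2i-|\beta|}e^{-|x|^2/40}.
\end{equation}
Conversely, suppose $|x|\le1$. If $d>1/\lambda$, let $Q$ be the root. Otherwise choose $k$ with $\lambda^{-2}r_k<d\le\lambda^{-1}r_k$, and let $Q$ be the level $k$ ancestor of the nearest leaf. In both cases $d\le r_k\lessapprox d$, $|x|\le r_k$ and $|t-t_Q|\le2hr_k^2$. Hence
\begin{equation}\label{lb}
d^{-(n-2)/2}\lessapprox|w_Q(X)|,\qquad d^{-n}\lessapprox V(X)\qquad(|x|\le1).
\end{equation}
For the wide wave, $|w_\infty|\ge|\gamma|\gtrsim e^{-|x|^2/4000}$, and each derivative of $w_\infty$ is $O(\langle x\rangle^C|\gamma|)$.

Normalize by setting
\[\hat w:=w/|w|,\qquad\hat V:=V/|w|^{p+1},\qquad\hat\NN:=\NN/|w|^p.\]
Measure derivatives in the norm $|\cdot|_X$. The preceding bounds and $p+1\le6$ give
\begin{equation}\label{symbols}
|D\hat w|\lessapprox\langle x\rangle^C,\qquad|\hat V|+|\hat\NN|+|D\hat\NN|\lessapprox e^{-|x|^2/100}.
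\end{equation}

We also have the separation property
\begin{equation}\label{sep}
\min(1,|X'-X|_X)\lessapprox\langle x\rangle^C\dist\big(\hat w(X),\C\hat w(X')\big).
\end{equation}
For $|x|\le1$, project onto the component $w_Q$ in \eqref{lb}, which satisfies $|w(X)|\lessapprox|w_Q(X)|$. Its factor $\mathbf k$ bounds the cosine of the angle between $w_Q(X)$ and $w_Q(X')$ by $e^{-|\tilde X-\tilde X'|^2/2}$, where $\tilde X=(t/r_k^2,x/r_k)$. For $|x|\ge1$, project onto $w_\infty$, which satisfies $|w(X)|\lessapprox|w_\infty(X)|$. The ratios of its entries determine $X$ through
\[\frac{\nabla\gamma}\gamma=-\frac x{2(1000+it)},\qquad\frac{\Delta\gamma}\gamma-\frac{\nabla\gamma}\gamma\cdot\frac{\nabla\gamma}\gamma=-\frac n{2(1000+it)},\]
with local Lipschitz constant $O(\langle x\rangle^C)$. This proves \eqref{sep}.

We use Wells's extension theorem \cite{W}, in the form given in \cite[\S1]{ALM}. Suppose that a real function $f$ and a vector field $\mathbf g$ on a subset of a Hilbert space obey
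\begin{equation}\label{whitney}
|f(z')-f(z)-\Re\ip{\mathbf g(z)}{z'-z}|\le M|z'-z|^2,\qquad|\mathbf g(z')-\mathbf g(z)|\le M|z'-z|.
\end{equation}
Then $f$ has a $C^1$ extension to the whole space whose gradient extends $\mathbf g$ and is $CM$-Lipschitz, with $C$ absolute.

At the points $z=e^{i\phi}\hat w(X)$, set $f:=\hat V(X)$ and $\mathbf g:=e^{i\phi}\hat\NN(X)$. This is well defined by \eqref{sep}. By \eqref{star},
\begin{equation}\label{df}
df=\Re\ip{dz}{\mathbf g},\qquad\ip z{\mathbf g}=(p+1)f,
\end{equation}
where $d$ is the differential in $(\phi,X)$.

We check \eqref{whitney} with $M\lessapprox1$. Let $z,z'$ have parameters $(\phi,X)$ and $(\phi',X')$, with $|\phi'-\phi|\le\pi$. If $|X'-X|_X\le c$, then \eqref{sep} and \eqref{symbols} give
\[|X'-X|_X+|\phi'-\phi|\lessapprox\langle x\rangle^C|z'-z|.\]
Integrate \eqref{df} along the segment joining the parameters. By \eqref{symbols} we obtain \eqref{whitney}, in either order, since the Gaussian factor absorbs the powers of $\langle x\rangle$. The case $|X-X'|_{X'}\le c$ is symmetric. In the remaining case \eqref{sep} gives $\langle x\rangle^{-C}+\langle x'\rangle^{-C}\lessapprox|z'-z|$, and \eqref{whitney} follows from the size bounds in \eqref{symbols}.

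Average the resulting extension over phase rotations, restrict it to the unit sphere, and extend it homogeneously of degree $p+1$. We obtain a real function $G_1$ obeying \eqref{G} with $A\lessapprox1$. By the second identity in \eqref{df},
\[G_1(w)=V,\qquad\nabla G_1(w)=\NN.\]

Only positivity is missing. By Cazenave and Naumkin \cite[Theorem 1.1]{CN}, for a large integer $N$ the datum $\langle x\rangle^{-N}$ gives a local solution $U$ of \eqref{nls} for which $U$ is continuous in $H^2$ and $\langle x\rangle^NU$ is continuous in $L^\infty$. Thus $|U|\sim\langle x\rangle^{-N}$ on $|t|\le h$ when $K$ is large. Put
\[u:=U\oplus w,\qquad G_2(z_0\oplus z):=\tfrac1{p+1}|z_0|^{p+1}+G_1(z).\]
Then $iu_t+\Delta u=\nabla G_2(u)$.

For $|x|\le1$ we have $|w|^{p+1}\lessapprox V$ by \eqref{ub} and \eqref{lb}. For $|x|\ge1$ we have $V\ge0$ and $|w|\lessapprox|U|$. Hence $G_2(u)\ge\beta|u|^{p+1}$ for some $\beta=K^{-C}$. Fix a smooth $\theta\ge\frac14$ that is constant on $(-\infty,0]$ and equals the identity on $[\frac12,\infty)$, and define
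\[G_K(z):=\beta|z|^{p+1}\theta\Big(\frac{G_2(z)}{\beta|z|^{p+1}}\Big),\qquad G_K(0):=0.\]
This function is positive away from the origin, obeys \eqref{G} with $A\lessapprox1$, and agrees with $G_2$ near every value of $u$. So $u$ solves \eqref{sys} for $G_K$, with energy $\lessapprox1$ and $2^K\lessapprox\iint|u|^{2p}$. This proves Proposition \ref{example} and Theorem \ref{lower}. \qed

\end{document}
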